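\documentclass[12pt]{amsart}
\usepackage{amssymb,amsmath}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}
\newtheorem{lemma}{Lemma}[section]
\newtheorem{prop}[lemma]{Proposition}
\newtheorem{cor}[lemma]{Corollary}
\newcommand{\dimension}{\mathrm{dim_H}\,}
\newcommand{\dist}{\operatorname{dist}}
\newcommand{\im}{\operatorname{Im}}
\newcommand{\ids}{\mathcal N}
\def\R{\mathbb R}
\def\Z{\mathbb Z}

\begin{document}

\title[Frequencies with zero-dimensional spectrum]{The Frequencies with Zero-Dimensional Spectrum for the Critical Almost Mathieu Operator}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that the spectrum of the critical almost Mathieu operator has zero Hausdorff dimension if and only if the denominators of the convergents of the frequency satisfy $\limsup n^{-1}\log q_n=\infty$. For every irrational frequency, we determine the dimension up to an absolute constant factor.
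\end{abstract}

\maketitle

\section{Introduction}

\noindent The almost Mathieu operator at critical coupling acts on $\ell^2(\Z)$ by
\[
(H_{\alpha,\theta}\psi)(j)=\psi(j+1)+\psi(j-1)+2\cos(2\pi\alpha j+\theta)\psi(j).
\]
Throughout, $\alpha\in(0,1)$ is irrational. The spectrum $S(\alpha)$ is then independent of $\theta$ and has zero Lebesgue measure \cite{Last,AK}. Its Hausdorff dimension depends on the arithmetic of $\alpha$.

Let $\alpha=[a_1,a_2,\dots]$, let $p_n/q_n$ be the convergents ($q_0=1$), and put
\[
L(\alpha)=\limsup_{n\to\infty}\frac{\log q_n}{n}.
\]
For $0<s\le\frac12$ define
\[
b_k(s)=\min\Big\{a_k+1,\ \log(a_k+1)+\frac1s\Big\},\qquad
F(s)=\liminf_{n\to\infty}\frac{\sum_{k=1}^n\log b_k(s)}{\log q_n},
\]
and let $D(\alpha)=\sup\{s\in(0,\frac12]:F(s)\ge s\}$, with $\sup\varnothing=0$.

\begin{theorem}\label{main}
For every irrational $\alpha$,
\[
\dimension S(\alpha)=0\quad\Longleftrightarrow\quad L(\alpha)=\infty .
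\]
More precisely, there are absolute constants $c,C>0$ such that
\begin{equation}\label{twosided}
c\,D(\alpha)\le\dimension S(\alpha)\le C\,D(\alpha),
\end{equation}
and, when $L(\alpha)<\infty$,
\begin{equation}\label{levy}
\frac{c}{L(\alpha)}\le\dimension S(\alpha)\le C\,\frac{\log(2+L(\alpha))}{L(\alpha)} .
\end{equation}
\end{theorem}

Thus the dimension vanishes for all Liouville numbers, and also for Diophantine numbers such as $e-2$. It is positive for all frequencies of bounded type, including the golden mean. Both bounds in \eqref{levy} have the right order. For $\alpha=[a,a,a,\dots]$ with large $a$, \eqref{twosided} gives a dimension of order $\log\log a/\log a$. If $a_k=\lceil e^{\Lambda k}\rceil$ when $k$ is a power of $2$ and $a_k=1$ otherwise, it gives the order $1/L(\alpha)$ for all $\Lambda\ge1$. The first example also shows that the value $\log2/\log a$, suggested for the box-counting dimension by Wilkinson and Austin \cite{WA}, is too small.

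Last and Shamis \cite{LS} proved that $\dimension S(\alpha)=0$ on a dense $G_\delta$ set of frequencies. Avila, Last, Shamis and Zhou \cite{ALSZ} extended this to all $\alpha$ with $\limsup q_n^{-1}\log q_{n+1}>0$. The bound $\dimension S(\alpha)\le\frac12$ holds for all irrational $\alpha$, by Becker, Jitomirskaya and Krasovsky \cite{BJK}. Using the semiclassical analysis of Helffer and Sj\"ostrand \cite{HS}, Helffer, Liu, Qu and Zhou \cite{HLQZ1,HLQZ2} found dense sets of frequencies, with all partial quotients eventually large, for which the dimension is positive and as small as desired. Recently Qu and Wang \cite{QW} proved a positive lower bound for almost every $\alpha$. Their argument requires $L(\alpha)<\infty$ and a positive density of indices with $a_k\ge2048$. Theorem~\ref{main} does not give the exact value of a positive dimension, and it leaves open Bellissard's conjecture (see \cite{LS}) that this value is the same for almost every $\alpha$.

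\smallskip
The method also gives a dichotomy for the integrated density of states $\ids$.

\begin{cor}\label{idscor}
If $\sup_n\frac1n(a_1+\dots+a_n)<\infty$, then $\ids$ is H\"older continuous. Otherwise the measure $d\ids$ is carried by a set of zero Hausdorff dimension, so $\ids$ is not H\"older continuous of any order.
\end{cor}

The second alternative holds for almost every $\alpha$, contrary to an expectation stated in \cite{QW}.

\medskip
Both results come from a scaling law that holds at every point of the spectrum. Let $P(i,j)=P(i,j;\theta,z)$ be the value at $j$ of the solution of $H_{\alpha,\theta}\psi=z\psi$ with $\psi(i)=0$, $\psi(i+1)=1$. Set
\[
X(m,z)=\max_{\theta\in\R}\Big(\sum_{0\le i,j<m}|P(i,j;\theta,z)|^2\Big)^{1/2},\qquad X_n(E)=X(4q_n,E).
\]
Such norms are used as length scales in subordinacy theory \cite{JL,KKL}. One should think of $1/X_n(E)$ as the width of the band of generation $n$ that contains $E$. Finally, let $\xi_n(y)=\dist(q_ny,\Z+\frac12)$.

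\begin{theorem}\label{scaling}
Let $E\in S(\alpha)$ and $n\ge0$, and write $a=a_{n+1}$, $\xi=\xi_n(\ids(E))$. Then, with absolute constants $c,C>0$,
\[
c\,\frac{a\,\xi}{\log(e/\xi)}-C\ \le\ \log\frac{X_{n+1}(E)}{X_n(E)}\ \le\ C\big(a\,\xi+\log(a+1)\big).
\]
\end{theorem}

In words, a band of generation $n+1$ is exponentially narrow unless it lies near the middle of its parent band, where position is measured by $\ids$. When all partial quotients are large, this picture goes back to \cite{HS} and is made quantitative in \cite{HLQZ2}. Theorem~\ref{scaling} assumes nothing about the other partial quotients. This is possible because of the following a priori bound.

\begin{theorem}\label{apriori}
There is an absolute constant $C$ such that $X(mq_n,E)\le C^mX_n(E)$ for all $E\in S(\alpha)$, $n\ge0$ and $m\ge4$.
\end{theorem}

Section~\ref{s:prel} collects known facts and four lemmas. Theorems~\ref{apriori} and~\ref{scaling} are proved in Sections~\ref{s:apriori} and~\ref{s:scaling}. Section~\ref{s:main} deduces Theorem~\ref{main} and Corollary~\ref{idscor}.

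\section{Preliminaries}\label{s:prel}

Constants, including those implied by $\lesssim$, $\asymp$ and $O(\cdot)$, are absolute unless stated otherwise. We write $\omega=2\pi\alpha$. Intervals of sites are intervals of integers.

\medskip
\paragraph{\bf Continued fractions}
We use the standard bounds
\[
\frac1{2q_{n+1}}<|q_n\alpha-p_n|<\frac1{q_{n+1}},\qquad a_{n+1}q_n\le q_{n+1}\le(a_{n+1}+1)q_n,
\]
and $q_{n+2}\ge2q_n$. Any $q_n$ consecutive points of an orbit $\theta+j\omega$ are $\pi/q_n$-separated and $4\pi/q_n$-dense modulo $2\pi$.

\medskip
\paragraph{\bf Lyapunov exponent and density of states}
Let $\gamma(z,y)$ be the Lyapunov exponent of the equation $H_{\alpha,\theta+iy}\psi=z\psi$, and let $\gamma(z)=\gamma(z,0)$. For almost every $\theta$, no solution grows faster than at the rate $\gamma(z,y)$ in either direction, and some solution grows at exactly this rate as $j\to+\infty$. By Bourgain--Jitomirskaya \cite{BJ} and Avila \cite[Appendix]{Avila},
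\begin{equation}\label{lyap}
\gamma(E)=0\quad(E\in S(\alpha)),\qquad\gamma(E,y)=\max\{\gamma(E),|y|\}\quad(E\in\R).
\end{equation}
The function $\ids$ is continuous, and $d\ids$ has support $S(\alpha)$. Put $M_E(r)=\ids(E+r)-\ids(E-r)$. For $E\in S(\alpha)$, the Thouless formula and \eqref{lyap} give
\begin{equation}\label{thouless}
\gamma(E+i\epsilon)=\frac12\int\log\Big(1+\frac{\epsilon^2}{(E-E')^2}\Big)d\ids(E')=\int_0^\infty\frac{\epsilon^2M_E(r)}{r^2+\epsilon^2}\,\frac{dr}r .
\end{equation}
For real $E$ and $\theta$ and a nonzero real solution $\psi$, the vector $(\psi(j+1),\psi(j))$ turns about the origin with mean angular velocity $\pi(1-\ids(E))$, see \cite{DS}.

\medskip
\paragraph{\bf Trigonometric polynomials}
If $G$ is a trigonometric polynomial of degree at most $m$ with values in a Hilbert space, Bernstein's inequalities state that
\[
\|G(\theta+iy)\|\le e^{m|y|}\max_\R\|G\|,\qquad\|G'(\theta+iy)\|\le me^{m|y|}\max_\R\|G\| .
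\]

\begin{lemma}\label{line}
Let $G\ne0$ have degree at most $6q$, and let $\|G\|$ attain its maximum over $\R$ at $\theta_*$. There is $y\in[1/q,2/q]$ such that $\|G(\theta+iy)\|\ge c\|G(\theta_*)\|$ whenever $|\theta-\theta_*|\le4\pi/q$.
\end{lemma}

\begin{proof}
The function $f(x)=\langle G(\theta_*+x/q),G(\theta_*)\rangle/\|G(\theta_*)\|^2$ belongs to the compact family of entire functions with $f(0)=1$ and $|f(x)|\le e^{6|\im x|}$. On this family, $\max_{1\le y\le2}\min_{|x|\le4\pi}|f(x+iy)|$ is continuous and positive.
\end{proof}

\paragraph{\bf The kernel $P$}
For $i<j$, $P(i,j)$ is the characteristic polynomial of the restriction of $H_{\alpha,\theta}$ to $(i,j)$. It is a trigonometric polynomial of degree $j-i-1$ in $\theta$, and for real $\theta$ its zeros in $z$ are real. Also $P(i+1,j+1;\theta)=P(i,j;\theta+\omega)$. Two solutions with Wronskian $w$ satisfy
\begin{equation}\label{wedge}
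\varphi(i)\psi(j)-\varphi(j)\psi(i)=w\,P(i,j).
\end{equation}
Hence $P$ is antisymmetric of rank two, and every solution satisfies
\begin{equation}\label{three}
P(i,j)\psi(k)=P(i,k)\psi(j)-P(j,k)\psi(i).
\end{equation}
Let $P_{I,J}$ be the submatrix indexed by $I\times J$, and let $P_I=P_{I,I}$. Matrix norms are Hilbert--Schmidt norms unless stated otherwise, and $\|\psi\|_I$ is the $\ell^2(I)$ norm. By \eqref{three},
\begin{equation}\label{threenorm}
\|P_{I,J}\|\,\|\psi\|_K\le\|P_{I,K}\|\,\|\psi\|_J+\|P_{J,K}\|\,\|\psi\|_I .
\end{equation}
Since $P(j,j+1)=1$, we have $X_n\ge\sqrt{q_n}$. The next three lemmas relate $P$ to the energy variable.

\begin{lemma}\label{energy}
Let $E\in\R$ and $I=[0,m)$.
\begin{enumerate}
\item[(a)] If $|z-E|X(m,E)\le K$, then $\|P_I(\theta,z)\|\asymp\|P_I(\theta,E)\|$ for real $\theta$, with constants depending only on $K$.
\item[(b)] If $10rX(m,E)\le1$, then $M_E(r)\le3/m$.
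\end{enumerate}
\end{lemma}

\begin{proof}
Let $\psi,\varphi$ be solutions at $z,E$ with the same values at $-1$ and $0$. Variation of constants gives $\varphi=(1-(z-E)V)\psi$ on $I$, where $(V\psi)(k)=\sum_{0\le j<k}P(j,k;E)\psi(j)$. The matrix $V$ is strictly triangular and $\|V\|\le X(m,E)$. By Cauchy--Schwarz and induction, the operator norm of $V^k$ is at most $\|V\|^k/\sqrt{k!}$. So $1-(z-E)V$ and its inverse have operator norms bounded in terms of $K$, and (a) follows from \eqref{wedge}.

For (b), take a unit eigenvector of the restriction of $H_{\alpha,\theta}$ to $I$ whose eigenvalue is within $r$ of $E$. It lies within $1/10$ of the line spanned by $P(-1,\cdot\,;E)$. By orthogonality there is at most one such eigenvalue. Cutting $\Z$ into intervals of length $m$ changes the eigenvalue count by at most two per cut.
\end{proof}

\begin{lemma}\label{weyl}
Let $\theta$ be real, let $z=E+i\epsilon$ with $\epsilon>0$, and let $\psi^+$ be the solution that is square summable at $+\infty$. Then
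\[
\|\psi^+\|_{[0,\infty)}\ge\epsilon\,\|P_{[0,m)}(\theta,E)\|\,\|\psi^+\|_{[m,\infty)} .
\]
\end{lemma}

\begin{proof}
Let $\psi^-$ be the solution that is square summable at $-\infty$. By Green's identity, the numbers $\im\big(\psi^\pm(m)\overline{\psi^\pm(m-1)}\big)$ have opposite signs and moduli $\epsilon\|\psi^+\|^2_{[m,\infty)}$ and $\epsilon\|\psi^-\|^2_{(-\infty,m)}$. So the Wronskian satisfies $|w|\ge2\epsilon\|\psi^+\|_{[m,\infty)}\|\psi^-\|_{(-\infty,m)}$. Now \eqref{wedge} gives the claim with $P(\theta,z)$ in place of $P(\theta,E)$. Finally, $|P(i,j;z)|\ge|P(i,j;E)|$ because the zeros are real.
\end{proof}

\begin{lemma}\label{ball}
Let $E\in S(\alpha)$, $0<\kappa\le1$ and $n\ge0$. There is $0<r\lesssim1/X_n(E)$ such that
\[
\kappa\,(rX_n(E))^\kappa\lesssim q_nM_E(r)\lesssim1 .
\]
\end{lemma}

\begin{proof}
Write $q=q_n$. By Bernstein's inequality, $\|P_{[0,4q)}\|\ge X_n/2$ on an interval of phases of length $1/(4q)$. Its translates by $-j\omega$, $0\le j<q$, are disjoint, and $\|P_{[0,5q)}\|\ge X_n/2$ on all of them. The mean over $\theta$ of the nonnegative function $\log(\|\psi^+\|_{[0,\infty)}/\|\psi^+\|_{[5q,\infty)})$ is $5q\gamma(z)$. So Lemma~\ref{weyl} gives $\gamma(E+6i/X_n)\ge c_0/q$.

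Choose $\epsilon\le6/X_n$ with $\gamma(E+i\epsilon)=c_0/q$. Since $\gamma$ is positive and harmonic in the upper half-plane, $\gamma(E+ir)/r$ is nonincreasing in $r$. By \eqref{thouless}, for $r\ge\epsilon$,
\[
M_E(r)\lesssim\gamma(E+ir)\le c_0r/(\epsilon q).
\]
Hence, for a large absolute $A$, the range $r>A\epsilon$ contributes at most half of the last integral in \eqref{thouless}. Thus $\int_0^{A\epsilon}M_E(r)\,dr/r\ge c_0/(2q)$, and some $r\le A\epsilon$ has $M_E(r)\ge\kappa c_0(r/A\epsilon)^\kappa/(2q)$. Also $M_E(r)\le M_E(A\epsilon)\lesssim1/q$.
\end{proof}

\section{Proof of Theorem~\ref{apriori}}\label{s:apriori}

Write $q=q_n$, $I_l=[lq,(l+1)q)$ and $X(m)=X(m,E)$. We first show that $X(6q)\lesssim X(4q)$.

Let $m\in\{5,6\}$ and suppose that $\Lambda=X(mq)/X((m-1)q)\ge4$. Apart from the corner block $P_{I_0,I_{m-1}}$ and its transpose, the matrix $P_{[0,mq)}$ is covered by $P_{[0,(m-1)q)}$ and $P_{[q,mq)}$. So the maximum of $\|P_{I_0,I_{m-1}}\|$, attained at some $\theta_*$, is at least $X(mq)/2$. Take $y$ from Lemma~\ref{line} for this block. By \eqref{threenorm} and Bernstein's inequality, every solution at a phase $\theta+iy$ with $|\theta-\theta_*|\le4\pi/q$ satisfies
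\[
\|\psi\|_{[q,(m-1)q)}\le\frac C\Lambda\big(\|\psi\|_{I_0}+\|\psi\|_{I_{m-1}}\big).
\]
Now let $\theta\in\R$ and $l\in\Z$ be arbitrary. Some $j\in((l-2)q,(l-1)q]$ brings $\theta+j\omega$ within $4\pi/q$ of $\theta_*$, and $j+[q,(m-1)q)$ contains $I_l$. Therefore every solution at the phase $\theta+iy$ satisfies
\[
\|\psi\|_{I_l}\le\frac C\Lambda\max_{|l'-l|\le m}\|\psi\|_{I_{l'}}\qquad(l\in\Z).
\]
Iterating, we get $\gamma(E,y)\ge\log(\Lambda/C)/(mq)$. But $\gamma(E,y)=y\le2/q$ by \eqref{lyap}. Hence $\Lambda\lesssim1$, and $X(6q)\lesssim X_n$.

Next apply Lemma~\ref{line} to $P_{[0,4q)}$. Shifting by a suitable $j\in[0,q)$, we obtain a line $\im\theta=y\le2/q$ on the whole of which $\|P_{[0,5q)}\|\gtrsim X_n$. On this line also $\|P_{[0,6q)}\|\lesssim X_n$, so \eqref{threenorm} gives $\|\psi\|_{[0,6q)}\lesssim\|\psi\|_{[0,5q)}$ for every solution. By iteration, $\|\psi\|_{[0,mq)}\le C^m\|\psi\|_{[0,5q)}$. Applying this to the rows and then to the columns of $P$, we get $\|P_{[0,mq)}\|\le C^mX_n$ on the line, with a new $C$. The same bound holds on the conjugate line, and hence on $\R$ by the maximum principle.\qed

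\section{Proof of Theorem~\ref{scaling}}\label{s:scaling}

\subsection{Outline of the proof}
Fix $n$ and write
\[
q=q_n,\quad a=a_{n+1},\quad\delta=q\omega-2\pi p_n,\quad h=q|\delta|\asymp1/a,\quad d_n=\log(X_{n+1}/X_n).
\]
Since $q_{n+1}\le2aq$, Theorem~\ref{apriori} gives
\begin{equation}\label{rough}
0\le d_n\lesssim a\qquad(E\in S(\alpha)).
\end{equation}
This proves Theorem~\ref{scaling} for bounded $a$, so from now on $a$ is large.

A translation by $q$ sites changes the phase by $\delta$. We show that consecutive blocks of a solution then satisfy, up to an error $O(h)$, the critical almost Mathieu equation with the small frequency $h/2\pi$ and a new energy $t$. In this equation solutions must cross a barrier of size $\exp(c|t|/h)$, and $|t|$ can be read off from $\xi_n(\ids(E))$.

The reappearance of the equation is familiar from \cite{HS,BF}. Here we derive it from \eqref{three} and an approximate form of Chambers' formula \cite{Chambers}. The derivation involves dividing by a number $\tau_0$, and the energies where $\tau_0$ is small are treated separately.

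\subsection{The equation for blocks}
Let $W=[0,4q)$, $X=X(5q,z)$ and $\theta_l=\theta+l\delta$. For a solution $\psi$ put $\Psi_l=(\psi(k+lq))_{k\in W}$. In this subsection $\theta$ lies in a strip $|\im\theta|\le Y/q$, and constants may depend on $Y$.

We use two facts repeatedly. By Bernstein's inequality, replacing $\theta$ by $\theta\pm\delta$ changes $P_I$ by $O(hX)$ when $|I|\le5q$. Also, submatrices of $P$ have rank at most two, so their trace norms and Hilbert--Schmidt norms are comparable.

For a $W\times W$ matrix $\Xi$ of operator norm at most one, define
\[
f(\theta)=\sum_{i,j\in W}\Xi_{ij}P(i,j),\qquad g(\theta)=\sum_{i,j\in W}\Xi_{ij}\big(P(i-q,j)+P(i,j-q)\big).
\]
These trigonometric polynomials have degree less than $5q$ and are $O(X)$.

\begin{lemma}\label{block}
Every solution satisfies
\[
\|f(\theta_l)(\Psi_{l+1}+\Psi_{l-1})-g(\theta_l)\Psi_l\|\lesssim hX(\|\Psi_l\|+\|\Psi_{l-1}\|).
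\]
\end{lemma}

\begin{proof}
We may take $l=0$. Put $R(i,k)=P(i,k)-P(i-q,k-q)$, so that $\|R_{[0,5q)}\|\lesssim hX$. Four applications of \eqref{three} give
\begin{multline*}
P(i,j)\psi(k+q)+P(i-q,j-q)\psi(k-q)-\big(P(i-q,j)+P(i,j-q)\big)\psi(k)\\
=\psi(j)R(i,k+q)-\psi(i)R(j,k+q)-\psi(j-q)R(i,k)+\psi(i-q)R(j,k).
\end{multline*}
Multiply by $\Xi_{ij}$, sum over $i,j$, and take the norm in $k\in W$. The coefficient of $\Psi_{-1}$ is $f(\theta-\delta)=f(\theta)+O(hX)$.
\end{proof}

Suppose that $|f(\theta_l)|\gtrsim X$. Then $\|P_W(\theta_l)\|\gtrsim X$, and $\|\Psi_{l\pm1}\|\asymp\|\Psi_l\|$ by \eqref{threenorm}. Hence
\begin{equation}\label{rec}
\Psi_{l+1}+\Psi_{l-1}=T_l\Psi_l+O(h\|\Psi_l\|),\qquad T_l=g(\theta_l)/f(\theta_l)=O(1).
\end{equation}
In particular, different choices of $\Xi$ give the same $T_l$ up to $O(h)$.

We use two choices. The \emph{norming matrix} at a point $(\theta,z)$ is $\Xi=\overline{P_W}/\|P_W\|$, for which $f=\|P_W\|$ at that point. The second choice is $\Xi_{j,j+q}=1$ for $0\le j<q$, with all other entries zero. For it, $f$ and $g$ become
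\[
\tau(\theta)=\sum_{j=0}^{q-1}P(j,j+q),\qquad\sigma(\theta)=\sum_{j=0}^{q-1}P(j-q,j+q).
\]
Let $\tau_k,\sigma_k$ be their Fourier coefficients.

\begin{lemma}\label{chambers}
$\tau=\tau_0+O(hX)$ and $\sigma=\sigma_0+\sigma_qe^{iq\theta}+\sigma_{-q}e^{-iq\theta}+O(hX)$.
\end{lemma}

\begin{proof}
For $0\le k<q$,
\[
\tau(\theta+k\omega)-\tau(\theta)=\sum_{j=0}^{k-1}\big(P(j,j+q;\theta+\delta)-P(j,j+q;\theta)\big).
\]
This is the trace of a matrix of rank at most four and norm $O(hX)$. Since $|k\omega-2\pi kp_n/q|\le|\delta|$, Bernstein's inequality gives $\tau(\theta+2\pi kp_n/q)=\tau(\theta)+O(hX)$. Averaging over $k$ keeps only the harmonics divisible by $q$. The same argument applies to $\sigma$. It remains to note that $\deg\tau<q$ and $\deg\sigma<2q$.
\end{proof}

\begin{lemma}\label{elliptic}
Let $z$ and $\theta$ be real, and suppose that \eqref{rec} holds for $l=0$ with $T_0=T\in[-2,2]$. Then
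\[
(4-T^2)\|P_W\|^2\le C\tau(\theta)^2+O(hX^2),
\]
where $C$ is absolute and the error term depends on the constants in \eqref{rec}.
\end{lemma}

\begin{proof}
Let $K_d=(P(j,k+dq))_{0\le j,k<q}$. Applying \eqref{rec} to the rows of $P$ gives $K_{d+1}+K_{d-1}=TK_d+O(hX)$ for $0\le d\le3$. Hence $\|P_W\|\le C(\|K_0\|+\|K_1\|)+O(hX)$. Since $K_{-1}=-K_1^{\mathsf T}+O(hX)$, we also have $K_1-K_1^{\mathsf T}=TK_0+O(hX)$. By \eqref{three},
\[
P(j,j+q)P(k,k+q)=K_1(j,k)K_1(k,j)+P(j+q,k+q)P(j,k).
\]
Summing over $j,k$ we obtain, up to $O(hX^2)$,
\[
\tau^2=\operatorname{Tr}K_1^2+\|K_0\|^2=\|K_1\|^2+(1-T^2/2)\|K_0\|^2 .
\]
To the same accuracy, $\|K_1\|^2\ge T^2\|K_0\|^2/4$. So $\tau^2$ is at least $(1-T^2/4)\|K_0\|^2$ and at least $\|K_1\|^2-\|K_0\|^2$, and the claim follows.
\end{proof}

\begin{lemma}\label{barrier}
Let $z=E\in S(\alpha)$ and $\theta\in\R$. Suppose that $\|P_W(\theta)\|\gtrsim X$, and that \eqref{rec} holds with $|T_l|\ge2+\rho$ for $|l|\le l_0\le a$. If $Ch\le\rho\lesssim1$ with $C$ large enough, then $d_n\ge c\sqrt\rho\,l_0-C$. The constants depend on those in the hypotheses.
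\end{lemma}

\begin{proof}
For $|l|\le l_0$ we have $\|\Psi_{l+1}\|+\|\Psi_{l-1}\|\ge(2+\rho/2)\|\Psi_l\|$. By induction, $\|\Psi_{l_0}\|+\|\Psi_{-l_0}\|\ge e^{c\sqrt\rho\,l_0}\|\Psi_0\|$. On the other hand, \eqref{threenorm} gives $\|P_W\|\,\|\Psi_{\pm l_0}\|\le2X_{n+1}\|\Psi_0\|$.
\end{proof}

\subsection{Energies where $\tau_0$ is not small}
Let $\Theta(T)=\arccos(T/2)$ for $|T|\le2$, extended by $0$ for $T>2$ and by $\pi$ for $T<-2$. Put
\[
\Phi(t)=\frac1{2\pi^2}\int_0^{2\pi}\Theta(t+2\cos x)\,dx .
\]
This function is continuous and nonincreasing, with $\Phi(-t)=1-\Phi(t)$ and $\Phi(t)=0$ for $t\ge4$. Differentiation gives $-\Phi'(t)\asymp\log(e/|t|)$ for $0<|t|\le1$, so
\begin{equation}\label{phi}
|\Phi(t)-\tfrac12|\asymp|t|\log(e/|t|)\qquad(|t|\le1).
\end{equation}

\begin{prop}\label{regular}
Let $z=E\in\R$ satisfy $X\le A|\tau_0|$, and let $a$ be large in terms of $A$. There are real numbers $t=O(1)$ and $\phi$ with the following properties, where all constants may depend on $A$.
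\begin{enumerate}
\item[(i)] For all real $\theta$ and all $l$, \eqref{rec} holds with $T_l=t+2\cos x_l$, where $x_l=q\theta_l+\phi$.
\item[(ii)] $\xi_n(\ids(E))=|\Phi(t)-\frac12|+O(h\log(1/h))$.
\item[(iii)] If $E\in S(\alpha)$, then $d_n\ge ca|t|-C$. If also $|t|\le\frac14$, then $d_n\lesssim a\rho\log(1/\rho)$, where $\rho=|t|+h$.
\end{enumerate}
\end{prop}

\begin{proof}[Proof of (i)]
By Lemma~\ref{chambers}, in each strip $|\im\theta|\le Y/q$ we have $\|P_W\|\asymp X$, and \eqref{rec} holds with $T_l=T(x_l)$. Here $T(x)=t+\lambda\cos x$, where $\lambda\ge0$ and $|t|+\lambda\le C_0$, and $C_0$ depends only on $A$. We must show that $\lambda=2+O(h)$.

The recurrence gives $q\gamma(E,Y/q)\le\log(|t|+\lambda\cosh Y+2)$. Taking $Y=0$, we get $q\gamma(E)\le Y_1:=\log(C_0+4)$. Taking $Y=Y_1$ and using \eqref{lyap}, we get $\lambda\cosh Y_1\ge2$. So we can fix $Y\ge Y_1$, depending only on $A$, such that $|T(x)|\ge10$ for $\im x\ge Y$.

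In this half-plane let $\mu(x)$ be the larger root of $\mu+\mu^{-1}=T(x)$. It is holomorphic and periodic, and $\mu(x)e^{ix}\to\lambda/2$ as $\im x\to\infty$. Hence the mean of $\log|\mu|$ over the line $\im x=Y$ is $Y+\log(\lambda/2)$.

For almost every $\theta$ with $\im\theta=Y/q$, take a solution that grows at the rate $\gamma(E,Y/q)=Y/q$. The vectors $v_l=\Psi_l-\mu(x_l)^{-1}\Psi_{l-1}$ satisfy $v_{l+1}=\mu(x_l)v_l+O(h\|\Psi_l\|)$. We have $\|\Psi_l\|\ge\|\Psi_{l-1}\|$ for some $l$, and then for all later $l$, because $|T|\ge10$. For these $l$, $\|v_l\|\asymp\|\Psi_l\|$. Since the points $x_l$ are equidistributed, $Y=Y+\log(\lambda/2)+O(h)$.
\end{proof}

\begin{proof}[Proof of (ii)]
We compute the rotation of solutions in a moving frame.

\smallskip\emph{The frame.} For real $\theta$, let $\Pi(\theta)\subset\R^W$ be the plane of restrictions of real solutions, that is, the range of $P_W(\theta)$. Since $\|P_W\|\asymp X$ and $\|P_W'\|\lesssim qX$, this plane moves with speed $O(q)$. Choose an orthonormal basis of $\Pi(\theta)$, $\theta\in\R$, whose derivatives are orthogonal to $\Pi(\theta)$, and measure angles in this basis.

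Let $B(\theta)$ be the matrix of the map $\Psi_0\mapsto\Psi_1$ from $\Pi(\theta)$ to $\Pi(\theta+\delta)$. It preserves orientation. By \eqref{three}, $\Psi_1$ is expressed through $\Psi_0$ and $P_{[0,5q)}$, which gives $\|B^{\pm1}\|\lesssim1$ and $\|B'\|\lesssim q$.

The vector $\chi(\theta)=(P(0,k))_{k\in W}\in\Pi(\theta)$ is a nowhere vanishing trigonometric polynomial of degree less than $4q$. In one period it meets almost every hyperplane at most $8q$ times. By Crofton's formula, the curve $\chi/\|\chi\|$ has length $O(q)$. Hence $\arg\chi(\theta_N)-\arg\chi(\theta_0)=O(q+Nh)$.

The linear map $\Psi_0\mapsto(\psi(1),\psi(0))$ sends $\chi$ to $(1,0)$. So, up to a sign and a bounded error, $\arg\Psi_N-\arg\chi(\theta_N)$ is the angle of $(\psi(Nq+1),\psi(Nq))$. Two lifts of $B(\theta)$ to angles that are continuous in $\theta$ differ by a constant multiple of $2\pi$. Thus, for any such lift and large $N$,
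\begin{equation}\label{rotation}
\frac{\arg\Psi_N}{\pi N}\equiv\pm q\,\ids(E)+O(h)\pmod1 .
\end{equation}

\smallskip\emph{Local coordinates.} Fix a real $\theta_*$. The symmetric part of $K_1=(P(j,k+q))_{0\le j,k<q}$ has rank at most four and trace $\tau$. So there is a real unit vector $u$, supported on $[0,q)$, such that $\langle K_1u,u\rangle$ has the sign of $\tau_0$ and modulus $\gtrsim X$ at $\theta_*$. This remains true for $|\theta-\theta_*|\le c/q$.

Put $u_l=\langle\Psi_l,u\rangle$, and let $G(\theta)$ be the matrix of $\Psi_0\mapsto(u_1,u_0)$. By \eqref{wedge}, $\det G=\pm\sqrt2\langle K_1u,u\rangle/\|P_W\|$, where the sign depends only on the orientation of the frame. We orient the frame so that $\det G>0$; the same orientation works for every $\theta_*$. On the interval $|\theta-\theta_*|\le c/q$ we have $\|G^{\pm1}\|\lesssim1$ and $\|G'\|\lesssim q$. While $\theta_l$ stays in this interval, (i) gives
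\begin{equation}\label{scalar}
u_{l+1}+u_{l-1}=T_lu_l+O(h)(|u_l|+|u_{l-1}|).
\end{equation}

One step of \eqref{scalar} turns $(1,0)$ by an angle in $(c,\pi-c)$. Hence $B(\theta)$ turns some vector by an angle in $(0,\pi)$, and we normalize its lift accordingly. The turning angles of different vectors differ by less than $\pi$. So this normalization does not depend on the vector, and it is continuous in $\theta$. During the $\asymp1/h$ steps that $\theta_l$ spends in the interval, the vectors $\Psi_l$ and $(u_l,u_{l-1})$ turn by the same angle up to $O(1)$.

\smallskip\emph{The scalar equation.} These steps split into $O(1)$ stretches on which either $|T_l|>2+C_1h$ or $|T_l|\le2+C_1h$. Take $C_1$ large. On a stretch of the first kind, the cone $\{\operatorname{sgn}(T_l)\,u_l/u_{l-1}\ge1\}$ is invariant, so the total turn is $\sum\Theta(T_l)+O(1)$.

On a stretch of the second kind, let $\Theta_l$ be the point of $[\sqrt h,\pi-\sqrt h]$ nearest to $\Theta(T_l)$. Then $T_l=2\cos\Theta_l+O(h)$. The argument of $v_l=u_l-e^{-i\Theta_l}u_{l-1}$ differs from the angle of $(u_l,u_{l-1})$ by less than $\pi$. By \eqref{scalar},
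\[
v_{l+1}=\big(e^{i\Theta_l}+O(\epsilon_l)\big)v_l,\qquad\epsilon_l=\frac{h+|\Theta_{l+1}-\Theta_l|}{\sin\Theta_l}.
\]
The imaginary parts of $v_{l+1}$ and $e^{i\Theta_l}v_l$ both have the sign of $u_l$. So the argument increases by $\Theta_l+O(\epsilon_l)=\Theta(T_l)+O(\epsilon_l)$. Moreover, $\sum\epsilon_l\lesssim\log(1/h)$, for two reasons. First, $\log\tan(\Theta_l/2)$ is $O(\log(1/h))$ and has $O(1)$ intervals of monotonicity. Second, uniformly in $s\in\R$,
\[
\int_0^{2\pi}\frac{dx}{\sqrt{h+|s-2\cos x|}}\lesssim\log(1/h).
\]

We add up these contributions and use the equidistribution of $x_l$. For large $N$ the left side of \eqref{rotation} equals $\Phi(t)+O(h\log(1/h))$, which proves (ii).
\end{proof}

\begin{proof}[Proof of (iii)]
The lower bound is trivial if $|t|\le Ch$. Otherwise choose $\theta$ so that $|T_0|=2+|t|$. Then $|T_l|\ge2+|t|/2$ for $|l|\le ca\sqrt{|t|}$, and Lemma~\ref{barrier} applies.

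For the upper bound, take a real solution and put $v_l=\Psi_l-e^{-ix_l}\Psi_{l-1}$. Then
\[
v_{l+1}=e^{ix_l}v_l+O(\rho\|\Psi_l\|),\qquad|\sin x_l|\,\|\Psi_l\|\lesssim\|v_l\|\lesssim\|\Psi_l\| .
\]
For $0\le l\le8a$, the point $x_l$ goes around the circle $O(1)$ times. Where $|\sin x_l|>\rho$, each step multiplies $\|v_l\|$ by at most $1+C\rho/|\sin x_l|$. The remaining $O(a\rho)$ steps form $O(1)$ stretches, and on them we use $\|\Psi_{l+1}\|\lesssim\|\Psi_l\|$. Each passage from $v_l$ to $\Psi_l$ costs a factor $O(1/\rho)$. Hence
\[
\|\Psi_l\|\le\exp\big(Ca\rho\log(1/\rho)\big)\|\Psi_0\|\qquad(0\le l\le8a).
\]
Apply this to the rows and columns of $P$, and note that $\log a\lesssim a\rho\log(1/\rho)$.
\end{proof}

\subsection{Energies where $\tau_0$ is small}

\begin{prop}\label{irregular}
There is an absolute $\eta>0$ such that if $E\in S(\alpha)$, $a\ge1/\eta$ and $|\tau_0(E)|\le\eta X_n(E)$, then $\xi_n(\ids(E))\ge\frac14$ and $d_n\ge\eta a$.
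\end{prop}

\begin{proof}
Consider any sequence of triples $(\alpha,n,E)$ with $E\in S(\alpha)$, $a\to\infty$ and $\tau_0(E)/X_n\to0$, where $X_n=X_n(E)$. It suffices to find a subsequence along which $\xi_n(\ids(E))\ge\frac14$ and $\liminf d_n/a>0$.

Put $z_\zeta=E+\zeta/X_n$. By Theorem~\ref{apriori} and Lemma~\ref{energy}(a), $X(5q,z_\zeta)\asymp X_n$ locally uniformly in $\zeta\in\mathbb C$. Let $\theta_*$ maximize $\|P_W(\theta,E)\|$, and let $f,g$ correspond to the norming matrix at $(\theta_*,E)$. By Montel's theorem we may assume that
\[
\tau_0(z_\zeta)/X_n\to\hat\tau(\zeta),\qquad f(\theta_*,z_\zeta)/X_n\to\hat f(\zeta),\qquad g(\theta_*,z_\zeta)/X_n\to\hat g(\zeta).
\]
The limits are entire and real on $\R$, with $\hat\tau(0)=0$ and $\hat f(0)=1$. Let $\hat T=\hat g/\hat f$. If $\hat f(\zeta)\ne0$, then at $(\theta_*,z_\zeta)$ the recurrence \eqref{rec} holds with $T_l=\hat T(\zeta)+o(1)$ for bounded $l$.

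\smallskip\emph{Step 1: $\hat\tau\not\equiv0$.} For fixed $N$, the diagonal blocks give $\|P_{[0,4Nq)}(\theta_*,E)\|^2\ge(N-o(1))X_n^2$. So for $\im\zeta>0$, Lemma~\ref{weyl} gives eventually
\begin{equation}\label{tail}
\|\psi^+\|^2_{[4Nq,\infty)}\le\frac2{N(\im\zeta)^2}\|\psi^+\|^2_{[0,\infty)} .
\end{equation}
Take $N=1$ and $\zeta=iK$, with $K$ large and $\hat f(iK)\ne0$. Then $\|\Psi_4\|+\|\Psi_5\|\lesssim\|\Psi_0\|/K$. Running \eqref{rec} backwards, we get $(|\hat T(iK)|+2)^4\gtrsim K$. Thus the meromorphic function $\hat T$ is not constant. By Picard's theorem and conjugation symmetry, there is $\zeta_0$ with $\im\zeta_0\ge0$, $\hat f(\zeta_0)\ne0$ and $\hat T(\zeta_0)\in(-1,1)$.

At $\zeta_0$, each step of \eqref{rec} preserves the positive definite form
\[
\|\Psi_l\|^2+\|\Psi_{l-1}\|^2-\hat T(\zeta_0)\operatorname{Re}\langle\Psi_l,\Psi_{l-1}\rangle
\]
up to a factor $1+o(1)$. So for each fixed $N\ge2$, every solution eventually has comparable norms on $[0,4Nq)$ and $[4Nq,8Nq)$, with absolute constants. If $\im\zeta_0>0$, this contradicts \eqref{tail} for large $N$. Hence $\zeta_0$ is real, and Lemmas~\ref{chambers} and~\ref{elliptic} give $\hat\tau(\zeta_0)\ne0$.

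\smallskip\emph{Step 2: the position.} By Lemma~\ref{chambers}, $\|P_W(\theta,z_{\zeta_0})\|/X_n$ is bounded below uniformly in real $\theta$. By Lemma~\ref{energy}(a), there is therefore $c_1>0$ such that eventually
\begin{equation}\label{nondeg}
\|P_W(\theta,z_\zeta)\|\ge c_1X_n\qquad(\theta\in\R,\ |\zeta|\le1).
\end{equation}
Fix a small real $\zeta\ne0$. Then $\hat\tau(\zeta)\ne0$, so Proposition~\ref{regular} applies to $z_\zeta$, with $A$ depending on $\zeta$. Let $t$ be the number it provides.

If $|t|<4-\epsilon$ with $0<\epsilon<1$, then $|t+2\cos x|\le2-\epsilon$ for some $x$. Lemma~\ref{elliptic} and \eqref{nondeg} then give $\epsilon c_1^2\le C\hat\tau(\zeta)^2+o(1)$. Since $\hat\tau(0)=0$, we can make $|t|\ge4-\epsilon$ for any prescribed $\epsilon$ by taking $\zeta$ small. Then Proposition~\ref{regular}(ii) gives $\xi_n(\ids(z_\zeta))\ge0.4$ eventually.

By Theorem~\ref{apriori} and Lemma~\ref{energy}(b) with $m=30q$, we also have $q|\ids(z_\zeta)-\ids(E)|\le0.1$ for small $\zeta$. Hence $\xi_n(\ids(E))\ge\frac14$.

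\smallskip\emph{Step 3: the barrier.} For $\zeta$ as in Step 2, choose a real $\theta'$ at which the coefficient in Proposition~\ref{regular}(i) has modulus $|t|+2\ge5$. Now let $f,g$ correspond to the norming matrix at $(\theta',E)$. By \eqref{nondeg} and Cauchy's estimates, there is $c_2>0$, depending only on $c_1$, with the following property. On the set $q|\theta-\theta'|\le c_2$, $X_n|z-E|\le c_2$, we have $|f|\ge c_1X_n/2$, and $g/f$ varies by at most $\frac12$.

We may assume that $|\zeta|\le c_2$. The coefficient in \eqref{rec} is independent of $\Xi$ up to $o(1)$, so $|g/f|\ge5-o(1)$ at $(\theta',z_\zeta)$. Hence $|g/f|\ge4$ at $(\theta,E)$ for $|\theta-\theta'|\le c_2/q$. Lemma~\ref{barrier}, with $\rho=2$ and $l_0$ proportional to $a$, gives $\liminf d_n/a>0$.
\end{proof}

\subsection{Proof of Theorem~\ref{scaling}}
If $|\tau_0|\le\eta X_n$, the theorem follows from Proposition~\ref{irregular} and \eqref{rough}. Otherwise, by Theorem~\ref{apriori}, Proposition~\ref{regular} applies with an absolute $A$.

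If $|t|\ge\frac14$, then $\xi\asymp1$ by (ii), and $d_n\asymp a$ by (iii) and \eqref{rough}. If $|t|\le\frac14$, put $\rho=|t|+h$. By (ii) and \eqref{phi},
\[
\xi+h\log(1/h)\asymp\rho\log(1/\rho).
\]
This gives $\rho\gtrsim\xi/\log(e/\xi)$ and $a\rho\log(1/\rho)\lesssim a\xi+\log a$. Both inequalities of the theorem now follow from (iii).\qed

\section{Proof of Theorem~\ref{main}}\label{s:main}

For fixed $s$, write $b_k=b_k(s)\ge2$ and $B_n=\sum_{k\le n}\log b_k\ge n\log2$. The function $F$ is nonincreasing, so $F(s)\ge s$ for $s<D(\alpha)$ and $F(s)<s$ for $s>D(\alpha)$. The next two lemmas therefore prove \eqref{twosided}. (If $D(\alpha)=\frac12$, the upper bound is trivial.)

\begin{lemma}
If $F(s)<s$, then $\dimension S(\alpha)\le Cs$.
\end{lemma}

\begin{proof}
Let $\kappa=Ks$, where $K\ge1$ is an absolute constant chosen below. We may assume that $\kappa\le1$. By Theorem~\ref{scaling}, for $E\in S(\alpha)$,
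\[
\log(X_k/X_{k-1})\ge U_k(\ids(E))-C,\qquad U_k(y)=\frac{c\,a_k\,\xi_{k-1}(y)}{\log(a_k+1)} .
\]
Put $\Omega_n=\exp(-\frac\kappa2\sum_{k\le n}U_k)$. Combining the last bound with $X_n\ge\sqrt{q_n}$, we get
\begin{equation}\label{weight}
X_n(E)^{-\kappa}\le C^nq_n^{-\kappa/4}\,\Omega_n(\ids(E)).
\end{equation}

The Lipschitz constant of $\log\Omega_n$ is $O(q_1+\dots+q_n)=O(q_n)$. So $\Omega_{k-1}$ is constant up to a bounded factor on each period of $U_k$, which has length $1/q_{k-1}$. The mean of $e^{-\kappa U_k/2}$ is at most
\[
\min\Big\{1,\frac{C\log(a_k+1)}{\kappa a_k}\Big\}\lesssim\frac{b_k^2}{a_k}.
\]
By induction, and since $q_n\le2^na_1\cdots a_n$, we obtain $q_n\int_0^1\Omega_n\le C^ne^{2B_n}$.

For each $E\in S(\alpha)$ take $r$ from Lemma~\ref{ball}. The interval $J=[\ids(E-r),\ids(E+r)]$ has length $O(1/q_n)$, so $\Omega_n$ is constant on it up to a bounded factor. By Lemma~\ref{ball} and \eqref{weight},
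\[
r^\kappa\lesssim\kappa^{-1}C^nq_n^{1-\kappa/4}\int_J\Omega_n .
\]
By Vitali's lemma, we can select disjoint intervals $[E-r,E+r]$ whose fivefold dilations cover $S(\alpha)$. The corresponding intervals $J$ have disjoint interiors. Therefore
\[
\sum r^\kappa\lesssim\kappa^{-1}q_n^{-\kappa/4}e^{C_2B_n}
\]
with $C_2$ absolute. For infinitely many $n$ we have $B_n\le s\log q_n$. If $K>4C_2$, the sum tends to zero along these $n$, and so $\dimension S(\alpha)\le\kappa$.
\end{proof}

\begin{lemma}
If $F(s)\ge s$, then $\dimension S(\alpha)\ge cs$.
\end{lemma}

\begin{proof}
Let $\mathcal K=\{k:a_k\ge8b_k\}$. For $k\in\mathcal K$, call the components of $\{y\in[0,1]:\xi_{k-1}(y)\le2b_k/a_k\}$ the intervals of level $k$. They have length $\ell_k=4b_k/(a_kq_{k-1})$. If $k'>k$ are in $\mathcal K$, then $\ell_kq_{k'-1}\ge8$. So each interval of level $k$ contains at least $\ell_kq_{k'-1}/2$ intervals of level $k'$.

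Define a probability measure $\nu$ on $[0,1]$ as follows. At each level of $\mathcal K$, divide the mass of every interval of the preceding level equally among the intervals it contains. If $\mathcal K$ is finite, spread the mass uniformly at the last stage. By induction, the ratio of mass to length for an interval of level $k$ is at most $\prod_{j\in\mathcal K,\,j\le k}a_j/(2b_j)$.

If $k'$ is the first element of $\mathcal K$ larger than $n$, then an interval $J$ of length $1/q_n$ meets at most $3q_{k'-1}/q_n$ intervals of level $k'$. Consequently, whether or not such a $k'$ exists,
\[
\nu(J)\le\frac6{G_n},\qquad G_n=q_n\prod_{k\in\mathcal K,\ k\le n}\frac{b_k}{a_k}.
\]
The ratios $G_k/G_{k-1}$ are at least $b_k$ for $k\in\mathcal K$, and at least $a_k\ge b_k/2$ otherwise. The product of two consecutive ratios is at least $2$. Hence $G_n\ge2^{-n}e^{B_n}$ and $G_n\ge2^{(n-1)/2}$, which together give $G_n\gtrsim e^{B_n/3}$.

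Let $\nu^*$ be the image of $\nu$ under $y\mapsto\min\{E\in S(\alpha):\ids(E)=y\}$. For $\nu^*$-almost every $E$ we have $a_k\xi_{k-1}(\ids(E))\le4b_k$ for all $k$. For such $E$ and large $n$, Theorem~\ref{scaling} and the hypothesis $F(s)\ge s$ give
\[
\log X_n(E)\lesssim n/s+\log q_n\lesssim B_n/s .
\]
Also $\log b_{n+1}=o(\log q_{n+1})=o(B_{n+1})$, so $B_{n+1}\le2B_n$ for large $n$.

Given a small $r$, choose $n$ with $1/X_{n+1}<10r\le1/X_n$. By Lemma~\ref{energy}(b), $M_E(r)\le1/q_n$. Thus
\[
\nu^*([E-r,E+r])\lesssim e^{-B_n/3}\lesssim r^{cs}.
\]
The mass distribution principle \cite[Proposition~2.3]{Falconer} completes the proof.
\end{proof}

It remains to estimate $D(\alpha)$ in terms of $L=L(\alpha)$. Note that $L\ge\frac12\log2$. From $B_n\ge n\log2$ we get $F(s)\ge(\log2)/L$, so $D(\alpha)\gtrsim1/L$. By concavity of the logarithm,
\[
B_n\le n\log\Big(\frac{\log q_n}n+1+\frac1s\Big).
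\]
If $L=\infty$, this gives $F\equiv0$ and $D(\alpha)=0$. If $L<\infty$, it gives $F(s)\le L^{-1}\log(L+1+1/s)$, and hence $D(\alpha)\lesssim L^{-1}\log(2+L)$. Theorem~\ref{main} is proved.\qed

\begin{proof}[Proof of Corollary~\ref{idscor}]
Put $A_n=a_1+\dots+a_n$. If $A_n=O(n)$, then \eqref{rough} gives $\log X_n=O(n+1)$ uniformly on $S(\alpha)$. By Lemma~\ref{energy}(b), $M_E(r)\le1/q_n\le2^{-(n-1)/2}$ for $E\in S(\alpha)$ and $r\le e^{-C(n+1)}$, where $C$ depends on $\alpha$. Since $\ids$ is locally constant off $S(\alpha)$, it is H\"older continuous.

Otherwise, restrict $n$ to a sequence along which $A_n/n\to\infty$. Then $\log q_n\le n\log(1+A_n/n)=o(A_n)$. Fix $0<\epsilon<\frac14$, and let $Y_n$ be the set of $y\in[0,1]$ for which
\[
\sum_{k\le n,\ \xi_{k-1}(y)<\epsilon}a_k\le A_n/2 .
\]
By Markov's inequality, $Y_n$ has measure at least $1-4\epsilon$. On $S_n=S(\alpha)\cap\ids^{-1}(Y_n)$, Theorem~\ref{scaling} gives $\log X_n\ge c_\epsilon A_n$ for large $n$. For any $\kappa\in(0,1]$, Lemma~\ref{ball} and Vitali's lemma then cover $S_n$ by intervals whose radii satisfy
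\[
\sum r^\kappa\lesssim\kappa^{-1}q_ne^{-\kappa c_\epsilon A_n}.
\]
These bounds are summable along the sequence. So $\limsup S_n$ has zero Hausdorff dimension, while its $d\ids$-measure is at least $1-4\epsilon$. Take the union over a sequence $\epsilon\to0$. The last assertion follows from the mass distribution principle.
\end{proof}

\end{document}
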